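\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin={2.8cm,3.2cm}]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\let\le=\leqslant
\let\ge=\geqslant
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal mass blow-up on tori and plane domains]
{Minimal mass blow-up solutions for the $L^2$ critical NLS
on flat tori and plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $H^1$ solutions of the focusing cubic Schr\"odinger equation
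\[
i\partial_tu+\Delta u+|u|^2u=0
\]
on a two-dimensional flat torus which have the mass of the ground state and blow up
in finite time. There is exactly one for each choice of a blow-up time, a blow-up
point, a velocity, a scale and a phase, and it is exponentially close to the
corresponding pseudo-conformal solution of the plane. The same classification holds
for the Dirichlet problem on an arbitrary open subset of $\R^2$, when the blow-up
point is interior. No symmetry, blow-up rate or additional regularity is assumed.
The main step is to show that trapped radiation cannot carry energy to infinite
frequency.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the blow-up solutions of smallest mass of the focusing
nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^2u=0,\qquad u(0,\cdot)=u_0\in H^1_0(\Omega).
\end{equation}
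Here $\Omega$ is either a flat torus $\R^2/\Gamma$, in which case $H^1_0=H^1$, or an
open subset of $\R^2$, on which $\Delta$ is the Dirichlet Laplacian. We do not require
this set to be smooth or bounded.

For $\Omega=\R^2$, Merle \cite{merle93} proved that the minimal mass blow-up solutions
are the pseudo-conformal transforms of the ground state. Minimal mass blow-up has also
been studied on tori and on domains since the works of Antonini \cite{antonini},
Burq, G\'erard and Tzvetkov \cite{bgt} and Banica \cite{banica}. In these settings there
are examples, and lower bounds on the blow-up rate. As far as we know, it has remained
open whether the examples are the only such solutions, and even whether all such
solutions blow up at the pseudo-conformal rate. We answer both questions on tori,
and at interior points of domains.

To state the results, we first recall the local theory. The mass $\|u\|_2^2$ and the energy
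\[
E(u)=\frac12\int|\nabla u|^2dx-\frac14\int|u|^4dx
\]
are the two conserved quantities that we shall use.

\begin{theorem}[\cite{ogawa}, {\cite[Section~3.6]{cazenave}}]\label{local.thm}
For every $u_0\in H^1_0(\Omega)$, \eqref{nls} has a maximal solution
$u\in C([0,T),H^1_0(\Omega))$. It is unique among solutions which are locally bounded
in time with values in $H^1_0(\Omega)$, and its mass and energy are constant. If $T<+\infty$,
then $\|\nabla u(t)\|_2\to+\infty$ as $t\uparrow T$.
\end{theorem}

The proof in these references is written for open sets, and applies unchanged to tori.
Let $Q\in H^1(\R^2)$ be the unique \cite{kwong} positive radial solution of
$\Delta Q-Q+Q^3=0$, and set $M=\|Q\|_2^2$. Weinstein's sharp inequality \cite{w83} reads
\begin{equation}\label{GN}
\|v\|_4^4\le\frac2M\|v\|_2^2\|\nabla v\|_2^2,\qquad v\in H^1(\R^2).
\end{equation}
It implies that solutions of mass less than $M$ are global; for tori, see
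\eqref{averaged} below. A solution of mass $M$ is said to have \emph{minimal mass}.

Given parameters
$\mathbf p=(T,x_0,a,\ell,\gamma)\in\R\times\Omega\times\R^2\times(0,\infty)\times\R/2\pi\mathbb Z$,
the function
\begin{equation}\label{S.def}
S_{\mathbf p}(t,x)=e^{i\gamma}\,e^{\frac{i}{\ell^2(T-t)}}\,e^{-i\frac{|x-x_0|^2}{4(T-t)}}
\frac1{\ell(T-t)}\,Q\Big(\frac{x-x_0-(T-t)a}{\ell(T-t)}\Big)
\end{equation}
is a minimal mass solution on $\R^2$ which blows up at time $T$. We transplant it to
$\Omega$ with a smooth cut-off $\chi_0$, equal to $1$ near $x_0$ and supported in a
small disc of $\Omega$. The result can be corrected into an exact solution.

\begin{theorem}\label{exist.thm}
For every $\mathbf p$ there exist $t_0,\kappa>0$ and a minimal mass solution
$U_{\mathbf p}\in C([T-t_0,T),H^1_0(\Omega))$ of the equation in \eqref{nls} such that
\[
\|U_{\mathbf p}(t)-\chi_0S_{\mathbf p}(t)\|_{H^1}\le e^{-\kappa/(T-t)}.
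\]
Any solution $u$ with $\|u(t)-\chi_0S_{\mathbf p}(t)\|_{H^1}=O((T-t)^n)$ for every $n$
coincides with $U_{\mathbf p}$.
\end{theorem}

We extend $U_{\mathbf p}$ backwards to its maximal interval of existence. Our main
result is that no other minimal mass blow-up takes place in $\Omega$.

\begin{theorem}\label{main.thm}
Let $u\in C([0,T),H^1_0(\Omega))$ be a solution of \eqref{nls} with $\|u_0\|_2^2=M$
which blows up at time $T<+\infty$. Then $|u(t)|^2\rightharpoonup M\delta_{x_0}$ as
$t\uparrow T$, for some $x_0\in\overline\Omega$. If $x_0\in\Omega$, which is always
the case on a torus, there is a unique $\mathbf p=(T,x_0,a,\ell,\gamma)$ such that
\[
u(t)=U_{\mathbf p}(t)\quad\text{for all }t\in[0,T).
\]
\end{theorem}

In particular, such a solution satisfies
\[
\lim_{t\uparrow T}(T-t)\|\nabla u(t)\|_2=\frac{\|\nabla Q\|_2}{\ell},
\qquad E(u_0)=\frac18\big(M|a|^2+\ell^2\|xQ\|_2^2\big)>0 .
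\]

The existence part of Theorem~\ref{exist.thm} is essentially known. It was proved in
\cite{bgt} for smooth bounded domains and $a=0$, following a one-dimensional
construction of Ogawa and Tsutsumi \cite{ot}; see also \cite{godet,gagnon}.
Concentration at one point and the lower bound $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$
go back to \cite{antonini,banica}. On the whole space, uniqueness under a prescribed
rate of convergence was obtained for multi-solitons and multi-bubbles in \cite{cf,csz}.
The closest unconditional result without pseudo-conformal symmetry is that of
Rapha\"el and Szeftel \cite{rs}, for an inhomogeneous nonlinearity on $\R^2$. There
the radiation can escape to spatial infinity, which it cannot do in our setting.

We follow the scheme by which Csobo and Genoud \cite{cg} treated the inverse-square
potential, and which originates in \cite{merle93,banica,hk}. At minimal mass, the energy
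stays nonnegative when $u$ is multiplied by any phase. For the quadratic phase attached
to the blow-up time, the virial identity shows that this energy is zero. The variational
characterization of $Q$ then identifies the solution.

In $\Omega$ the phase has to be truncated, and the twisted energy is only known to
tend to a limit $e_*\ge0$. This limit is the energy of radiation whose mass tends to
zero and whose frequency tends to infinity. Such radiation may come back to the soliton
infinitely often before time $T$. Our main task, carried out in
Proposition~\ref{compact.prop}, is to prove that $e_*=0$. We estimate the flux of
energy towards high \emph{temporal} frequencies, in a frame which rotates with the
soliton. By the commutator argument that Constantin, E and Titi \cite{cet} introduced for
the Euler equations, this flux is cubic in the time increments of $u$. A virial estimate with a
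logarithmic loss then shows that its average over dyadic scales is small.
Truncated virial functionals were used to control the remainder near $Q$ in
\cite{rs,dodson}, among other works.

\subsection{The boundary case $x_0\in\partial\Omega$}

We do not settle the separate question, studied in \cite{banica}, whether minimal mass
blow-up can occur on the boundary of a smooth domain. It is excluded there under
geometric conditions, and whenever it is excluded Theorem~\ref{main.thm} is a complete
classification. This also applies to radial solutions in a disc, which must concentrate
at the centre. At a boundary point, the virial inequality \eqref{convex} below acquires a
term of the wrong sign, which we cannot control.

\medskip
\noindent\emph{Notation.} We write $(v,w)=\re\int v\bar w$, $f(u)=|u|^2u$ and
\[
Q_{\lam,c,\theta}=\frac{e^{i\theta}}{\lam}Q\Big(\frac{\cdot-c}{\lam}\Big),\qquad
\|v\|_\lam^2=\|\nabla v\|_2^2+\lam^{-2}\|v\|_2^2 .
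\]
Functions supported in a disc of $\Omega$ are also viewed as functions on $\R^2$.
We fix $\chi_*\in C_c^\infty(B(0,1))$ with $0\le\chi_*\le1$, $\chi_*=1$ on $B(0,\frac12)$
and $(1-\chi_*^2)^{1/2}$ smooth, and let $\chi_{r,x_1}=\chi_*((\cdot-x_1)/r)$.
Since $1-\chi_*$ is smooth and nonnegative, $|\nabla\chi_*|^2\lesssim1-\chi_*^2$.
We take $\chi_0=\chi_{r_0,x_0}$, where the disc $B(x_0,2r_0)$ embeds in $\Omega$.
We often use the inequality (see \cite{ogawa})
\begin{equation}\label{sob}
\|v\|_p\le C\sqrt p\,\|v\|_2^{2/p}\|v\|_{H^1}^{1-2/p},\qquad 2\le p<\infty,
\quad v\in H_0^1(\Omega).
\end{equation}

\section{The ground state and functions of small energy}

We need a quantitative form of the variational characterization of $Q$. The material of
this section is classical. Let $L_+=-\Delta+1-3Q^2$, $L_-=-\Delta+1-Q^2$ and
$\cL w=L_+\re w+iL_-\im w$. By \cite{w85,kwong}, for every real $g\in L^2(\R^2)$ with
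$(g,Q)\ne0$ there are $\nu,C>0$ such that
\begin{equation}\label{coercive}
(\cL w,w)\ge\nu\|w\|_{H^1}^2-C\big[(w,Q)^2+(w,|y|^2Q)^2+|(w,yQ)|^2+(w,ig)^2\big],
\quad w\in H^1(\R^2).
\end{equation}

\begin{proposition}\label{stab.prop}
There is $\delta_0>0$ with the following properties.

\smallskip\noindent
{\rm(a)} If $v\in H^1(\R^2)$ satisfies $\|v\|_2^2\le M$ and $E(v)<\delta_0\|\nabla v\|_2^2$,
there exist $\lam\sim\|\nabla v\|_2^{-1}\sim\|v\|_4^{-2}$, $c\in\R^2$ and $\theta\in\R$ such that
\begin{equation}\label{stab}
\|v-Q_{\lam,c,\theta}\|_\lam^2+\lam^{-2}(M-\|v\|_2^2)\lesssim E(v).
\end{equation}

\noindent
{\rm(b)} Suppose that $v\in C(I,H^1(\R^2))$ satisfies these hypotheses at each time, and that
$F=i\partial_tv+\Delta v+f(v)$ belongs to $C(I,L^2)$. Then the parameters can be chosen of
class $C^1$, with
\begin{equation}\label{mod}
|\lam'|+|c'|+\lam|\theta'-\lam^{-2}|\lesssim\sqrt{E(v)}+\lam\|F\|_2 .
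\end{equation}
\end{proposition}

\begin{proof}
Optimizing sequences for \eqref{GN} are compact up to symmetries \cite{hk}. Hence
$v=e^{i\theta}\lam^{-1}(Q+w)((\cdot-c)/\lam)$, where $w$ is as small as we wish in $H^1$
if $\delta_0$ is small. By the implicit function theorem there is a unique such
decomposition, with $\theta$ taken modulo $2\pi$, for which
\begin{equation}\label{orth}
(w,|y|^2Q)=0,\qquad(w,yQ)=0,\qquad(w,iQ)=0 .
\end{equation}
Let $d=M-\|v\|_2^2=-2(w,Q)-\|w\|_2^2\ge0$. As $E(Q)=0$, we have
\[
\lam^2E(v)-\tfrac12d=\tfrac12(\cL w,w)+O(\|w\|_{H^1}^3)\ge\tfrac\nu4\|w\|_{H^1}^2-Cd^2
\]
by \eqref{coercive}. Since $d$ is small, \eqref{stab} follows.

In case (b), $v\in C^1(I,H^{-1})$, so the parameters are $C^1$. Differentiating
\eqref{orth} gives a linear system for $(\lam\lam',\lam c',\lam^2\theta'-1)$. Its matrix is
an $O(\|w\|_2)$ perturbation of a fixed invertible diagonal matrix, and its right-hand
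side is $O(\|w\|_{H^1}+\lam^2\|F\|_2)$. This proves \eqref{mod}.
\end{proof}

\section{Construction of minimal mass blow-up solutions}\label{constr.sec}

In the rest of the paper we replace $u(t)$ by $\bar u(T-t)$, so that blow-up occurs as
$t\downarrow0$, and we take $x_0$ as the origin. If
\begin{equation}\label{pc}
u(t,x)=t^{-1}e^{i|x|^2/4t}w(s,y),\qquad s=-1/t,\quad y=x/t,
\end{equation}
a direct computation gives
\begin{equation}\label{pc2}
i\partial_tu+\Delta u+f(u)=t^{-3}e^{i|x|^2/4t}\big(i\partial_sw+\Delta w+f(w)\big).
\end{equation}
After changing the sign of $\gamma$, \eqref{S.def} becomes the image $S$ of the soliton
$Q_{\ell,a,\gamma+s/\ell^2}$ under \eqref{pc}. Let $\Sigma=\chi_0S$ and
$\Psi=i\partial_t\Sigma+\Delta\Sigma+f(\Sigma)$. By the exponential decay of $Q$, there is
$\kappa>0$ such that
\begin{equation}\label{error}
\|\Psi(t)\|_2+|E(\Sigma(t))-E(S)|\lesssim e^{-6\kappa/t}
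\end{equation}
for small $t$. Let $\cU(t,t')$ be the real-linear propagator of
\begin{equation}\label{lin}
i\partial_tw+\Delta w+2|\Sigma|^2w+\Sigma^2\bar w=0\quad\text{in }\Omega.
\end{equation}
It preserves $L^2$, $H^1_0$, the domain of $\Delta$, and the form $(w_1,iw_2)$. As in the
plane \cite{w85,bw}, its growth is only polynomial.

\begin{lemma}\label{lin.lem}
There is $n_0$ such that $\|\cU(t,t')\|_{L^2\to L^2}\lesssim\min(t,t')^{-n_0}$ for all
small $t,t'>0$.
\end{lemma}

\begin{proof}
It suffices to prove the bound on $H^1_0$. Indeed, the bound on $H^{-1}$ then follows from
$(\cU(t,t')w_1,iw_2)=(w_1,i\,\cU(t',t)w_2)$, and the bound on $L^2$ by interpolation.
By density, we consider a solution $w$ with values in the domain of $\Delta$.

Choose a real $\phi\in C_c^\infty(\Omega)$ equal to $|x|^2$ near $\supp\chi_0$. Set
$\lam=\ell t$, $\psi=\frac\phi{4t}+\gamma-\frac1{\ell^2t}$ and $g=e^{-i\psi}w$. Then
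$\Sigma=e^{i\psi}|\Sigma|$ and $\partial_tg=-i\cL_tg+Bg$, where
\begin{align*}
\cL_tg&=-\Delta g+\lam^{-2}g-|\Sigma|^2(2g+\bar g),\\
Bg&=-\frac1{4t}(2\nabla\phi\cdot\nabla g+g\Delta\phi)-\frac{i}{16t^2}(|\nabla\phi|^2-4\phi)g .
\end{align*}
The function $|\nabla\phi|^2-4\phi$ vanishes on $\supp\Sigma$, and
\[
t^{-1}|\Sigma|^2+\big|\partial_t|\Sigma|^2\big|
+t^{-1}|\nabla\phi|\,\big|\nabla|\Sigma|^2\big|\lesssim t^{-3}.
\]
Therefore $\mathcal G=(\cL_tg,g)$ satisfies, after integration by parts,
\begin{equation}\label{G}
|\mathcal G'|=\big|((\partial_t\cL_t)g,g)+2(\cL_tg,Bg)\big|\lesssim t^{-1}\|g\|_\lam^2 .
\end{equation}

Let $P$ be the radial, exponentially decaying solution of $L_+P=|y|^2Q$, for which
$(P,Q)\neq0$. The eight functions
\[
iQ,\quad Q+y\cdot\nabla Q,\quad i|y|^2Q,\quad P,\quad\partial_1Q,\quad\partial_2Q,
\quad iy_1Q,\quad iy_2Q,
\]
which we denote by $\eta_k$, span a real space which is invariant under $-i\cL$ and on which
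$(-i\cL)^4=0$; see \cite{w85}. They generate solutions $e^{is}e^{-is\cL}\eta_k$ of the
linearized equation around $e^{is}Q$. Applying the transformations that send $e^{is}Q$ to $S$,
we get solutions $Y_k$ of the linearized equation around $S$. The functions $\chi_0Y_k$
solve \eqref{lin} up to an error which is exponentially small in $L^2$. Hence
$\alpha_k=(w,i\chi_0Y_k)$ satisfies $|\alpha_k'|\lesssim t^{10}\|w\|_2$.

Let $Z(y)=\lam(\chi_0g)(at+\lam y)$. Since $e^{is\cL}\eta_k$ is a polynomial of degree at
most $3$ in $s$, we have $|(Z,i\eta_k)|\lesssim t^{-3}\sum_l|\alpha_l|$. Moreover,
\[
\mathcal G=\lam^{-2}(\cL Z,Z)+\|(1-\chi_0^2)^{1/2}g\|_\lam^2+O(\|g\|_2^2).
\]
We apply \eqref{coercive}, with $P$ as the last test function. For a large constant $C_1$
and small $t$, it gives
\[
\mathcal F:=\mathcal G+C_1t^{-8}\sum\alpha_k^2\gtrsim\|g\|_\lam^2+t^{-8}\sum\alpha_k^2 .
\]
Together with \eqref{G}, this yields $|\mathcal F'|\lesssim\mathcal F/t$. As $\mathcal F$ and
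$\|w\|_{H^1}^2$ are comparable up to fixed powers of $t$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist.thm}]
\emph{Step 1: Existence.} We use Merle's compactness method \cite{merle90}. Let
$t_n\downarrow0$, let $u_n$ be the solution with $u_n(t_n)=\Sigma(t_n)$, and set
$w=u_n-\Sigma$. Assume that $\|w(t')\|_{H^1}\le e^{-\kappa/t'}$ for $t'\in[t_n,t]$.
By \eqref{sob}, $w$ solves \eqref{lin} with a right-hand side whose $L^2$ norm is
$O(\|\Psi\|_2+t^{-1}\|w\|_{H^1}\|w\|_2)$. Lemma~\ref{lin.lem}, Duhamel's formula and
Gronwall's lemma give $\|w(t)\|_2\lesssim e^{-5\kappa/t}$. Next,
\[
E(\Sigma(t_n))-E(\Sigma(t))=E(\Sigma+w)-E(\Sigma)=\tfrac12\|\nabla w\|_2^2+O(t^{-2}\|w\|_2),
\]
so that $\|w(t)\|_{H^1}\lesssim e^{-2\kappa/t}$ by \eqref{error}. This improves the assumed
bound, which therefore holds on $[t_n,t_0]$ for some $t_0$ independent of $n$.

Along a subsequence, $u_n(t)$ converges weakly in $H^1_0$ and strongly in $L^4_{\rm loc}$, for
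every $t\in(0,t_0]$. The limit is a solution and obeys the same bound. By
Theorem~\ref{local.thm} it is continuous with values in $H^1_0$, and its mass is
$\lim_{t\to0}\|\Sigma(t)\|_2^2=M$.

\medskip
\noindent\emph{Step 2: Uniqueness.} Let $\Sigma+w_1$ and $\Sigma+w_2$ be solutions with
$\|w_l\|_{H^1}=O(t^n)$ for all $n$. Then $w=w_1-w_2$ solves \eqref{lin} with a right-hand side
bounded by $C\sum_l(t^{-1}|w_l|+|w_l|^2)|w|$. By H\"older's inequality and \eqref{sob},
the $L^2$ norm of this function is at most $Cp\,t^{n_0}\|w\|_2^{1-2/p}$, uniformly in $p\ge4$.
We write Duhamel's formula from $t'$ to $t$ and let $t'\to0$. By Lemma~\ref{lin.lem},
\[
\|w(t)\|_2\le Cp\int_0^t\|w(\tau)\|_2^{1-2/p}d\tau,
\qquad\text{hence}\qquad\|w(t)\|_2\le(2Ct)^{p/2}.
\]
As in Yudovich's argument (see \cite{ogawa}), we let $p\to\infty$ and find $w=0$ for small $t$.
Theorem~\ref{local.thm} concludes the proof.
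\end{proof}

\section{Classification of minimal mass blow-up solutions}

Throughout this section, $u$ is a solution on $(0,T]$ with mass $M$ and energy $E_0$, such that
$\|\nabla u(t)\|_2\to\infty$ as $t\downarrow0$. We write $j=\im(\bar u\nabla u)$. All
estimates are for small $t$, with constants that may depend on $u$.

\subsection{Concentration}

\begin{proposition}\label{conc.prop}
There is $x_0\in\overline\Omega$ such that $|u(t)|^2\rightharpoonup M\delta_{x_0}$. If
$x_0=0\in\Omega$, then $u=R+\eps$ with $R=\chi_0Q_{\lam,c,\theta}$, where the
parameters are $C^1$ functions of $t$ and
\begin{gather}
\|\eps\|_\lam+|\lam'|+|c'|+\lam|\theta'-\lam^{-2}|\lesssim1,\qquad\lam+|c|\lesssim t,
\label{apriori}\\
\|i\partial_t\eps+\Delta\eps\|_2\lesssim\lam^{-1}.\label{eps.eq}
\end{gather}
\end{proposition}

\begin{proof}
If $\Omega\subset\R^2$, we extend $u$ by zero. For small $r$ and $\eta>0$, choose
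$g\in C_c^\infty(B(0,r))$ with $0\le g\le1$ and $0<\int g^2\le(1+\eta)\int g^4$. Applying
\eqref{GN} to $g(\cdot-x')u$ and integrating in $x'$, we get
\begin{equation}\label{averaged}
\|u\|_4^4\le\frac{2(1+\eta)}M\Big(\sup_{x'}\int_{B(x',r)}|u|^2\Big)\|\nabla u\|_2^2+C_{r,\eta}.
\end{equation}
Since $\|u\|_4^4=2\|\nabla u\|_2^2-4E_0$, the supremum tends to $M$ as $t\to0$.

Fix a small $r_0$, and points $x_t$ such that the mass outside $B(x_t,r_0/8)$ tends to zero.
Let $\chi_1=\chi_{r_0,x_t}$ and $\chi_2=(1-\chi_1^2)^{1/2}$. Then
$\|\nabla u\|_2^2=\|\nabla(\chi_1u)\|_2^2+\|\nabla(\chi_2u)\|_2^2+O(1)$, and \eqref{sob} gives
\begin{equation}\label{ims}
E(\chi_1u)+\tfrac12\|\nabla(\chi_2u)\|_2^2\le C+\int_{|x-x_t|>r_0/2}|u|^4
\le C+o(1)\|u\|_{H^1(|x-x_t|>r_0/4)}^2 .
\end{equation}
Both terms on the left are nonnegative, so both are $o(\|\nabla u\|_2^2)$. Thus
Proposition~\ref{stab.prop}(a) applies to $\chi_1u$, with $\lam\to0$ and $|c-x_t|\le r_0/6$.
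It shows that the last squared norm in \eqref{ims} is
$O(1+E(\chi_1u)+\|\nabla(\chi_2u)\|_2^2)$. The left-hand side of \eqref{ims} is therefore
bounded. By \eqref{stab},
\[
\|\chi_1u-Q_{\lam,c,\theta}\|_\lam+\|\chi_2u\|_\lam\lesssim1,
\qquad\text{and so}\qquad\|u-\chi_1Q_{\lam,c,\theta}\|_\lam\lesssim1 .
\]
As $\chi_1Q_{\lam,c,\theta}$ has constant phase, it follows that $\|j\|_1\lesssim1$.
For bounded Lipschitz $\varphi$ we have $\frac d{dt}\int\varphi|u|^2=2\int\nabla\varphi\cdot j$.
Taking $\varphi=\min(1,\dist(\cdot,c(t')))$, we see that $c(t)$ satisfies the Cauchy criterion
as $t\to0$. Its limit is the point $x_0$.

If $x_0=0\in\Omega$, we repeat the argument with $x_t=0$ and $\chi_1=\chi_0$. Then $\chi_0u$
solves the equation on $\R^2$ with the error
$2\nabla\chi_0\cdot\nabla u+u\Delta\chi_0+(\chi_0^3-\chi_0)f(u)$, which is bounded in $L^2$.
Now \eqref{mod} gives \eqref{apriori}. In turn,
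$\|i\partial_tR+\Delta R+f(R)\|_2\lesssim\lam^{-1}$ and
$|f(u)-f(R)|\lesssim\lam^{-2}|\eps|+|\eps|^3$, which proves \eqref{eps.eq}.
\end{proof}

From now on $x_0=0\in\Omega$. We call $(r,x_1)$ \emph{admissible} at time $t$ if
\[
100\lam|\log\lam|\le r\le r_0/8\qquad\text{and}\qquad|x_1-c|\le r/8.
\]
To such a pair we attach
\[
\chi=\chi_{r,x_1},\qquad A=\Omega\setminus B(x_1,r/4),\qquad\mu=\int_A|u|^2 .
\]

\begin{lemma}\label{loc.lem}
Let $(r,x_1)$ be admissible, and let $v=e^{-i\psi}u$ with $\psi$ real and smooth near
$\supp\chi$. Then
\begin{gather}
\mu\lesssim\lam^2,\qquad\int_A|\nabla u|^2\lesssim1,\qquad
\int_{|x-x_1|>r/3}(|u|^4+|u|^6)\lesssim\mu,\label{ext}\\
E(\chi v)=\frac12\int\chi^2|\nabla v|^2-\frac14\int|u|^4+O(r^{-2}\mu).\label{locE}
\end{gather}
If $E(\chi v)\lesssim1$, there is $\wt Q=Q_{\tilde\lam,\tilde c,\tilde\theta}$ with
$|\tilde\lam-\lam|+|\tilde c-c|=o(\lam)$ such that
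\begin{equation}\label{loc}
\|\chi v-\wt Q\|_\lam^2\lesssim E(\chi v),\qquad\mu\lesssim\lam^2E(\chi v)+e^{-r/(10\lam)} .
\end{equation}
\end{lemma}

\begin{proof}
Since $Q+|\nabla Q|\lesssim e^{-|y|}$, we have $|R|+|\nabla R|\lesssim\lam^{10}$ on $A$. The first
two bounds in \eqref{ext} thus follow from \eqref{apriori}. The third follows from
\eqref{sob} applied to $\zeta u$, where $\zeta$ is a cut-off at scale $r$ supported in $A$,
because $\|\zeta u\|_{H^1}\lesssim1+\lam/r$. The identity
$\|\nabla(\chi v)\|_2^2=\int\chi^2|\nabla v|^2-\int\chi\Delta\chi|u|^2$ now gives \eqref{locE}.

We have $\|\nabla(\chi v)\|_2^2\ge\frac12\|\chi u\|_4^4\gtrsim\lam^{-2}$, so
Proposition~\ref{stab.prop}(a) applies to $\chi v$ and provides $\wt Q$. Both $|\wt Q|$ and
$|Q_{\lam,c,\theta}|$ are $o(1)$-close to $|\chi u|$ in $L^2$, which gives the relation between
their parameters. Finally, $\mu=\int_A|\chi v|^2+M-\|\chi v\|_2^2$, and \eqref{loc} follows
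from \eqref{stab}.
\end{proof}

\subsection{Virial identities}

Let $\psi(t,x)$ be real, $C^1$ in $t$, smooth in $x$ and supported in $\supp\chi_0$. We shall
use the standard identities
\begin{align}
\frac d{dt}\int\psi|u|^2&=\int\psi_t|u|^2+2\int\nabla\psi\cdot j,\label{V1}\\
\frac d{dt}\int\nabla\psi\cdot j&=\int\nabla\psi_t\cdot j+2\int\nabla^2\psi(\nabla u,\nabla\bar u)
-\frac12\int\Delta^2\psi|u|^2-\frac12\int\Delta\psi|u|^4,\label{V2}
\end{align}
which hold for $H^1$ solutions by mollification. Fix a smooth, radial, convex function $\Phi$ on
$\R^2$, equal to $|y|^2$ for $|y|\le1$ and affine in $|y|$ for $|y|\ge2$. For an admissible
pair which is $C^1$ in time, let
\[
\phi=\chi_0\,r^2\Phi\Big(\frac{x-x_1}r\Big).
\]
Then $\phi=|x-x_1|^2$ on $B(x_1,r)$, and everywhere
\begin{equation}\label{phi}
\begin{gathered}
|\phi|+|\nabla\phi|\lesssim r,\qquad-Cr\le\nabla^2\phi\le C,\qquad|\Delta^2\phi|\lesssim r^{-2},\\
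|\phi_t|+|\nabla\phi_t|\lesssim|r'|+|x_1'| .
\end{gathered}
\end{equation}

We first work in a window which is only logarithmically larger than the soliton. Let
\[
z(t)=\frac1M\int\chi_0x|u|^2dx .
\]
By \eqref{apriori}, $z=c+O(\lam^2)$. The weight $\chi_0x$ is affine near the soliton, so
\eqref{V1}--\eqref{V2} show that $z''$ is bounded. Hence $z'$ and $z/t$ have a common limit
$a_*$ as $t\to0$. Until the end of Subsection~\ref{compact.sec}, the objects
$\chi,A,\mu,\phi$ refer to the pair
\[
r=100\lam|\log\lam|,\qquad x_1=z .
\]
We define $\rho>0$, $\beta$ and a phase $\psi$ by
\[
\rho^2=\int\phi|u|^2,\qquad\beta\rho=\int\nabla\phi\cdot j,\qquad
\psi=\frac12z'\cdot(x-z)+\frac\beta{4\rho}|x-z|^2 .
\]
Inserting $u=R+\eps$ and using \eqref{apriori}, we find $\rho\sim\lam$ and $|\beta|\lesssim1$.
The energies of the radiation inside and outside the window are measured by
\[
m(t)=E(e^{-i\psi}\chi u)\ge0,\qquad b(t)=\frac12\int(1-\chi^2)|\nabla u|^2 .
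\]
The inequality $m\ge0$ is a localized form of Banica's Cauchy--Schwarz inequality
\cite{banica}. We keep track of its defect.

\begin{proposition}\label{virial.prop}
The function $m$ is bounded, and for small $t_*>0$,
\begin{equation}\label{morawetz}
\int_0^{t_*}\frac{m}{\lam|\log\lam|}\,dt<\infty .
\end{equation}
As $t\to0$, $\beta$ and $\rho/t$ have a common limit $\beta_*$, and
\begin{equation}\label{estar}
m+b\longrightarrow e_*:=E_0-\tfrac18(M|a_*|^2+\beta_*^2).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{ext}, $\int_A|j|\lesssim\lam$. The definitions, \eqref{V1} and \eqref{phi} therefore give
\begin{equation}\label{moments}
\begin{gathered}
\int\chi^2|u|^2=M+O(\lam^2),\qquad\int\chi^2(x-z)|u|^2=O(\lam^2),\qquad
\int\chi^2j=\frac M2z'+O(\lam),\\
\int\chi^2|x-z|^2|u|^2=\rho^2+O(r\lam^2),\qquad
\int\chi^2(x-z)\cdot j=\frac{\beta\rho}2+O(r\lam).
\end{gathered}
\end{equation}
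Hence
\begin{equation}\label{m}
m=E(\chi u)-\int\chi^2\nabla\psi\cdot j+\frac12\int\chi^2|\nabla\psi|^2|u|^2
=E(\chi u)-\frac18(M|z'|^2+\beta^2)+O(r).
\end{equation}
By \eqref{locE}, $E(\chi u)=E_0-b+o(1)$. So $m$ is bounded, and \eqref{loc} gives
\begin{equation}\label{mu}
\mu\lesssim\lam^2m+\lam^{10}.
\end{equation}

We have $\phi_t=-2z'\cdot(x-z)$ on $B(z,r)$, and $|\phi_t|+|\nabla\phi_t|\lesssim r/\lam$
everywhere. By \eqref{V1} and \eqref{moments}, $(\rho^2)'=2\beta\rho+O(r\lam)$, that is,
\begin{equation}\label{rho}
\rho'=\beta+O(r).
\end{equation}
Similarly, \eqref{V2}, \eqref{phi} and \eqref{ext} give
\[
(\beta\rho)'\ge-M|z'|^2+4\int\chi^2|\nabla u|^2-2\int|u|^4-Cr-Cr^{-2}\mu .
\]
By \eqref{locE} and \eqref{m}, the right-hand side is $\beta^2+8m+O(r+r^{-2}\mu)$.
By \eqref{mu}, $r^{-2}\mu\le o(1)m+r$. Using \eqref{rho}, we arrive at
\begin{equation}\label{convex}
\beta'\ge\frac{7m}\rho-C|\log\rho| .
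\end{equation}
Consequently
\[
\Big(\frac\beta{|\log\rho|}\Big)'=\frac{\beta'}{|\log\rho|}+\frac{\beta^2+O(r)}{\rho|\log\rho|^2}
\ge\frac{7m}{\rho|\log\rho|}-C,
\]
which proves \eqref{morawetz}.

We turn to the convergence of $\beta$. By \eqref{convex}, $\beta'+\rho^{-1/2}\ge0$ for small $t$.
The bounded function $Y=\beta^2+4\rho^{1/2}$ satisfies
\[
Y'=2\beta(\beta'+\rho^{-1/2})+O(1).
\]
Thus $Y'\ge-C$ where $\beta>0$, and $Y'\le C$ where $\beta<0$. If $\beta$ has no zero near $t=0$,
then $Y$ converges, and so does $\beta$. Suppose instead that the zeros of $\beta$ accumulate
at $0$. Compare $Y(t)$ with its value at the nearest zero to the right of $t$ if $\beta(t)>0$,
and to the left if $\beta(t)<0$. This shows that $Y\to0$, so $\beta\to0$. In both cases $\beta$ has a
limit $\beta_*$, and $\rho/t\to\beta_*$ by \eqref{rho}. Finally, \eqref{estar} follows from \eqref{m}.
\end{proof}

\subsection{Compactness}\label{compact.sec}

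We now show that no energy is lost to infinite frequency.

\begin{proposition}\label{compact.prop}
We have $e_*=0$.
\end{proposition}

Fix $t_*$ such that the previous estimates hold on $(0,2t_*]$. For an integer $k\ge2$, let
\[
h=2^{-k},\qquad I_k=\{t\in(0,t_*]:h\le\lam(t)^2\},
\]
and denote by $\av\cdot$ the average over $s\in[-h,h]$. For $t\in I_k$ and $|s|\le h$ we have
$\lam(t+s)=\lam(t)(1+O(\lam))$. With $\omega=\lam(t)^{-2}$, we set
\[
u_s(t)=e^{-i\omega s}u(t+s),\qquad\delta_s=u_s-u,\qquad v=\av{u_s},\qquad
q=\frac{\delta_h-\delta_{-h}}{2h}.
\]
Averaging the equation $i\partial_su_s=-\Delta u_s+\omega u_s-f(u_s)$ gives
\begin{equation}\label{v.eq}
iq=-\Delta v+\omega v-\av{f(u_s)}.
\end{equation}
The part of the action which is removed by the averaging is
\[
H_k(t)=E_0+\frac\omega2M-E(v)-\frac\omega2\|v\|_2^2 .
\]

\begin{lemma}\label{flux.lem}
Uniformly in $k$ and $t\in I_k$, we have $\|q\|_2\lesssim h^{-1/2}$ and
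\begin{gather}
H_k=\tfrac12\av{\|\nabla(u_s-v)\|_2^2}+O(h\lam^{-2}+\sqrt h),\label{H}\\
|H_k'|\lesssim h\lam^{-3}+\sqrt k\,F_k+\lam^{-1}G_k.\label{flux}
\end{gather}
Here $F_k,G_k$ are nonnegative measurable functions which vanish outside $I_k$ and satisfy
\begin{equation}\label{sums}
\sum_kF_k(t)\lesssim1,\qquad\sum_kG_k(t)\lesssim m(t).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Increments.} For $w\in H^1_0(\Omega)$, let
$D_k(w)=h^{-1/2}\|\min(1,-h\Delta)w\|_2$. By the spectral theorem, for $|s|\le h$,
\[
\|(e^{is\Delta}-1)w\|_2\le2\sqrt h\,D_k(w),\qquad\sum_kD_k(w)^2\lesssim\|\nabla w\|_2^2 .
\]
By \eqref{apriori}, $|\theta'(t+s)-\omega|\lesssim\lam^{-1}$, so
$\|e^{-i\omega s}R(t+s)-R(t)\|_\lam\lesssim h\lam^{-2}$. For $\eps$ we use
\eqref{eps.eq}, Duhamel's formula and $\omega h\|\eps\|_2\lesssim h/\lam$. We obtain
\begin{equation}\label{incr}
\|\delta_s\|_{H^1}\lesssim1,\qquad\|\delta_s\|_2^2\lesssim hF_k,\qquad
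\text{where }F_k=D_k(\eps)^2+h\lam^{-2}\text{ on }I_k.
\end{equation}
The first bound in \eqref{sums} is clear. In particular $\|\delta_s\|_2^2\lesssim h$ and
$\|q\|_2\lesssim h^{-1/2}$.

Now freeze $\chi$ at time $t$. The function $s\mapsto\chi\eps(t+s)$ also satisfies
\eqref{eps.eq}, and the same argument gives
\begin{equation}\label{incr2}
\|\chi\delta_s\|_2\lesssim\sqrt h\,D_k(\chi\eps)+h/\lam .
\end{equation}
Let $\wt Q$ be given by Lemma~\ref{loc.lem} for $e^{-i\psi}\chi u$, and let
$\wt\chi=\chi_{2r,z}$. Then $\chi\eps=w_1+w_2$, with
\[
w_1=\wt\chi e^{i\psi}(e^{-i\psi}\chi u-\wt Q),\qquad w_2=\wt\chi e^{i\psi}\wt Q-\chi R .
\]
Since $|\nabla\psi|\lesssim|\log\lam|$ on $\supp\wt\chi$, \eqref{loc} gives
$\|\nabla w_1\|_2^2\lesssim m$. In the variable $(x-c)/\lam$, the phase $\psi$ is a quadratic
polynomial with coefficients $O(\lam)$. Hence $\|\wt Q-Q_{\lam,c,\theta}\|_2\lesssim\lam$, so that
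$\tilde\lam/\lam-1$, $(\tilde c-c)/\lam$ and $e^{i\tilde\theta}-e^{i\theta}$ are $O(\lam)$.
It follows that
\[
\|\Delta(\wt Q-Q_{\lam,c,\theta})\|_2+\|\Delta((e^{i\psi}-1)\wt Q)\|_2\lesssim\lam^{-1}.
\]
The cut-offs only add $O(1)$ errors, and thus
$D_k(w_2)\le\sqrt h\|\Delta w_2\|_2\le C_2\sqrt h/\lam$. We define
$G_k=(D_k(\chi\eps)-C_2\sqrt h/\lam)_+^2$ on $I_k$. Then $G_k\le D_k(w_1)^2$, which proves the
second bound in \eqref{sums}, and \eqref{incr2} becomes
\begin{equation}\label{incr3}
\|\chi\delta_s\|_2^2\lesssim h(G_k+h\lam^{-2}).
\end{equation}

\medskip
\noindent\emph{Step 2: The value of $H_k$.} Every $u_s$ has mass $M$ and energy $E_0$. Hence
\[
H_k=\tfrac12\av{\|\nabla(u_s-v)\|_2^2}+\tfrac\omega2\av{\|u_s-v\|_2^2}
-\tfrac14\int\big(\av{|u_s|^4}-|v|^4\big).
\]
Here $u_s-v=\delta_s-\av{\delta_s}$ has average zero, and
$|v|\le|R|+|\eps|+\av{|\delta_s|}$. By Taylor's formula, the last two terms are at most
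\[
C\sup_s\int(\lam^{-2}+|\eps|^2+|\delta_s|^2)|\delta_s|^2\lesssim h\lam^{-2}+\sqrt h
\]
in absolute value, where we used \eqref{incr} and \eqref{sob}. This is \eqref{H}.

\medskip
\noindent\emph{Step 3: The flux.} The function $v$ is $C^1$ with values in $H^1_0$, and
\[
\partial_tv=i\omega v+q-iq_1,\qquad q_1=\omega'\av{s\delta_s}.
\]
Let $\mathcal C=\av{f(u_s)}-f(v)$. By \eqref{v.eq}, $-\Delta v+\omega v-f(v)=iq+\mathcal C$,
and this function is orthogonal to $iv$. Therefore
\[
H_k'=\frac{\omega'}2\av{\|u_s-v\|_2^2}+(q,q_1)-(\mathcal C,q-iq_1).
\]
As $|\omega'|\lesssim\lam^{-3}$, the first two terms are $O(h\lam^{-3})$. In the Taylor expansion
of $\mathcal C$ the linear term averages to zero, so
$|\mathcal C|\lesssim\av{(|v|+|u_s-v|)|u_s-v|^2}$. Also
$|q_1|\lesssim h^{-1}\av{|\delta_s|}$. By the inequalities of Young and Jensen,
\begin{equation}\label{cubic}
|(\mathcal C,q-iq_1)|\lesssim\frac1h\sup_s\int(|R|+|\eps|+|\delta_s|)|\delta_s|^3 .
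\end{equation}

We estimate the three terms with \eqref{sob}. First,
$\|\delta_s\|_3^3+\|\delta_s\|_4^4\lesssim\|\delta_s\|_2^2\lesssim hF_k$.
Next, $|R|\lesssim\lam^{-1}\chi^3+1$ and $\|\chi\delta_s\|_{H^1}\lesssim1$, so \eqref{incr3} gives
\[
\int|R||\delta_s|^3\lesssim\lam^{-1}\|\chi\delta_s\|_2^2+hF_k
\lesssim h(\lam^{-1}G_k+h\lam^{-3}+F_k).
\]
Finally, $F_k\ge h$ implies $(hF_k)^{-1/k}\le h^{-2/k}=4$. Using the Lebesgue exponent $k$, we get
\[
\int|\eps||\delta_s|^3\le\|\eps\|_{L^k}\|\delta_s\|_{L^{3k/(k-1)}}^3
\lesssim\sqrt k\,(hF_k)^{1-1/k}\lesssim\sqrt k\,hF_k .
\]
Inserting these bounds in \eqref{cubic} proves \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{compact.prop}]
Fix a small $\eta>0$. Constants named $C$ in this proof do not depend on $\eta$.

\medskip
\noindent\emph{Step 1: Stopping times.} Since $\lam\lesssim t$, for large $k$ there is a unique
$t_k\in(0,t_*)$ with
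\begin{equation}\label{tk}
h\int_{t_k}^{t_*}\lam^{-3}dt=\eta,
\end{equation}
and $t_k\downarrow0$. As $|(\lam^{-2})'|\lesssim\lam^{-3}$, we have for large $k$
\begin{equation}\label{hsmall}
h\lam^{-2}\le h\lam(t_*)^{-2}+C\eta\le2C\eta\le1\quad\text{on }[t_k,t_*].
\end{equation}
Thus $[t_k,t_*]\subset I_k$, and $|\log\lam|\le k$ on this interval. For any fixed
$\tau\in(0,t_*)$ and large $J$, it follows that
\[
\int_{t_J}^{t_*}\frac m\lam\,dt\le J\int_0^\tau\frac m{\lam|\log\lam|}\,dt
+\int_\tau^{t_*}\frac m\lam\,dt.
\]
By \eqref{morawetz}, we conclude that
\begin{equation}\label{oJ}
\int_{t_J}^{t_*}\frac m\lam\,dt=o(J)\quad\text{as }J\to\infty .
\end{equation}
Moreover $\int_{t_k}^{t_{k-1}}\lam^{-3}dt=\eta/(2h)$. Since $\lam^{-3}\le h^{-3/2}$ there,
$t_{k-1}-t_k\ge\eta\sqrt h/2$. Hence $[t_k-h,t_{k-1}+h]\subset[t_{k+1},t_{k-2}]$ for large $k$,
say for $k\ge k_0$.

\medskip
\noindent\emph{Step 2: Choice of the scale and of the time.} Let $\bar m_k(t)=\av{m(t+s)}$ and
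\[
\Theta_k=\int_{t_k}^{t_*}\Big(\sqrt k\,F_k+\frac{G_k}\lam\Big)dt
+\int_{t_k}^{t_{k-1}}\frac{\bar m_k+\lam}\lam\,dt .
\]
By \eqref{sums}, Fubini's theorem and \eqref{oJ},
\[
\sum_{k=k_0}^J\Theta_k\lesssim\sqrt J+\int_{t_{J+1}}^{t_*}\frac m\lam\,dt=o(J).
\]
So $\Theta_k\to0$ along a subsequence, to which we restrict ourselves. The last integral in
$\Theta_k$ is the integral of $\lam^2(\bar m_k+\lam)$ against the measure $\lam^{-3}dt$, of total
mass $\eta/(2h)$. There is thus $\tau_k\in[t_k,t_{k-1}]$ such that
\begin{equation}\label{good}
\lam^2(\bar m_k+\lam)=o(h)\quad\text{at }t=\tau_k .
\end{equation}
In particular $\bar m_k(\tau_k)\to0$, because $h\le\lam^2$. The continuity of $u$ in $H^1$ gives
$H_k(t_*)\to0$. Integrating \eqref{flux} over $[\tau_k,t_*]$ and using \eqref{tk}, \eqref{H} and
\eqref{hsmall}, we obtain
\begin{equation}\label{high}
\av{\|\nabla(u_s-v)\|_2^2}\le C\eta+o(1)\quad\text{at }t=\tau_k .
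\end{equation}

\medskip
\noindent\emph{Step 3: Conclusion.} We work at $t=\tau_k$. Let $0\le\zeta\le1$ vanish on
$B(z,0.35r)$ and equal $1$ outside $B(z,0.45r)$, with $|\nabla\zeta|\lesssim1/r$. Over a time
$|s|\le h$, both $z$ and $r$ change by $o(r)$. Hence $\zeta^2\ge1-\chi(t+s)^2$, and
$\supp\zeta$ lies outside $B(z(t+s),r(t+s)/3)$. By \eqref{ext}, \eqref{mu} and \eqref{good},
\[
\|\zeta f(u_s)\|_2\lesssim1,\qquad N^2:=\int_{\supp\zeta}|v|^2\le\av{\mu(t+s)}=o(h).
\]
Pairing \eqref{v.eq} with $\zeta^2v$ and dropping the term $\omega\|\zeta v\|_2^2$, we find
\[
\|\zeta\nabla v\|_2^2\lesssim r^{-2}N^2+N(1+\|q\|_2)=o(1).
\]
On the other hand, \eqref{estar} gives $\av{b(t+s)}=e_*-\bar m_k+o(1)=e_*+o(1)$. Therefore, by
\eqref{high},
\[
2e_*+o(1)\le\av{\|\zeta\nabla u_s\|_2^2}
=\|\zeta\nabla v\|_2^2+\av{\|\zeta\nabla(u_s-v)\|_2^2}\le C\eta+o(1).
\]
Since $\eta$ is arbitrary, and $e_*\ge0$ by \eqref{estar}, we have $e_*=0$.
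\end{proof}

\subsection{Classification}

It remains to twist $u$ by the truncated pseudo-conformal phase and to integrate the virial
identity from the blow-up time.

\begin{proof}[Proof of Theorem~\ref{main.thm}]
The first assertion is in Proposition~\ref{conc.prop}. Assume that $x_0=0\in\Omega$.
By \eqref{apriori}, the pair $(\sqrt t,0)$ is admissible. We denote by $\chi_1,A_1,\mu_1,\phi_1$
the objects attached to it, and set
\begin{gather*}
\psi_1=\frac{\phi_1}{4t},\qquad v=e^{-i\psi_1}u,\qquad e(t)=E(v),\\
m_1=E(\chi_1v)\ge0,\qquad b_1=\frac12\int(1-\chi_1^2)|\nabla v|^2 .
\end{gather*}

\medskip
\noindent\emph{Step 1: The twisted energy tends to zero.} We have
\begin{equation}\label{twist}
e=E_0-\int\nabla\psi_1\cdot j+\frac12\int|\nabla\psi_1|^2|u|^2 .
\end{equation}
On $B(z,r)\subset B(0,\sqrt t)$ we have $\nabla\psi_1=x/2t$, and
$|\nabla\psi_1|\lesssim t^{-1/2}$ everywhere. By \eqref{ext} and \eqref{moments},
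\[
e=E_0-\frac{Mz\cdot z'+\beta\rho}{4t}+\frac{M|z|^2+\rho^2}{8t^2}+o(1).
\]
Propositions~\ref{virial.prop} and~\ref{compact.prop} show that $e(t)\to e_*=0$.

\medskip
\noindent\emph{Step 2: It vanishes to infinite order.} By \eqref{locE},
$e=m_1+b_1+O(\mu_1/t)$. So $m_1$ is bounded and \eqref{loc} applies. As $\lam\lesssim t$ and
$\sqrt t/\lam\gtrsim\lam^{-1/2}$, we get, for every $n$,
\begin{equation}\label{control}
t^{-2}\mu_1\le Cm_1+C_n\lam^n,\qquad m_1+b_1\le2e+C_n\lam^n .
\end{equation}
We differentiate \eqref{twist} by means of \eqref{V1}--\eqref{V2}, and substitute
$u=e^{i\psi_1}v$. The result is
\begin{multline*}
e'=-2\int\nabla^2\psi_1(\nabla v,\nabla\bar v)+\frac12\int\Delta\psi_1|v|^4
+\frac12\int\Delta^2\psi_1|v|^2\\
-\int\nabla(\partial_t\psi_1+|\nabla\psi_1|^2)\cdot\im(\bar v\nabla v).
\end{multline*}
On $B(0,\sqrt t)$ we have $\nabla^2\psi_1=\frac1{2t}\mathrm{Id}$ and
$\partial_t\psi_1+|\nabla\psi_1|^2=0$. Outside this disc, \eqref{phi} gives
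\[
-Ct^{-1/2}\le\nabla^2\psi_1\le Ct^{-1},\qquad|\Delta^2\psi_1|\lesssim t^{-2},\qquad
|\nabla(\partial_t\psi_1+|\nabla\psi_1|^2)|\lesssim t^{-3/2}.
\]
Using \eqref{ext}, \eqref{locE} and then \eqref{control}, we deduce that
\[
e'\le-\frac2tm_1+C\big(t^{-1/2}b_1+t^{-2}\mu_1+t^{-3/2}\sqrt{\mu_1b_1}\big)
\le t^{-1/2}(Ce+C_n\lam^n).
\]
Let $\bar\lam(t)=t\sup_{t'\le t}\lam(t')/t'$. This function is nondecreasing, and
$\lam\le\bar\lam\lesssim t$. Since $t^{-1/2}$ is integrable and $e(0^+)=0$, Gronwall's lemma and
\eqref{control} yield
\begin{equation}\label{flat}
m_1+b_1+\mu_1\le C_n\bar\lam^n\quad\text{for every }n.
\end{equation}

\medskip
\noindent\emph{Step 3: Identification.} The function $\chi_1u$ solves the equation on $\R^2$ with
the error
\[
F=iu\,\partial_t\chi_1+2\nabla\chi_1\cdot\nabla u+u\Delta\chi_1+(\chi_1^3-\chi_1)f(u).
\]
Recall that $|\nabla\chi_1|^2\lesssim t^{-1}(1-\chi_1^2)$. By \eqref{flat} and \eqref{ext},
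\begin{equation}\label{rest}
\|F\|_2+\|(1-\chi_1)u\|_{H^1}\le C_n\bar\lam^n\quad\text{for every }n .
\end{equation}
Let $w(s,y)=t(\chi_1v)(t,ty)$, $s=-1/t$, be the function associated with $\chi_1u$ by \eqref{pc}.
Then
\[
\|w\|_2^2\le M,\qquad E(w)=t^2m_1,\qquad\|w\|_4^2\sim t/\lam\gtrsim1 .
\]
By \eqref{pc2}, $w$ solves the equation with an error of $L^2$ norm $t^2\|F\|_2$.
Proposition~\ref{stab.prop} provides $C^1$ parameters $\hat\lam\sim\lam/t$, $\hat c$ and
$\hat\theta$ such that, for every $n$,
\begin{equation}\label{final}
\|w-Q_{\hat\lam,\hat c,\hat\theta}\|_{\hat\lam}+|\partial_s\hat\lam|+|\partial_s\hat c|
+\hat\lam|\partial_s\hat\theta-\hat\lam^{-2}|\le C_n\bar\lam^n .
\end{equation}
Since $ds=t^{-2}dt$, the case $n=3$ gives $|\partial_t\hat\lam|\lesssim\bar\lam$. So $\hat\lam$ has a
limit $\ell\ge0$ as $t\to0$. If $\ell=0$, then $\lam(t)/t\lesssim t\bar\lam(t)$, and hence
$\bar\lam(t)\lesssim t^2\bar\lam(t)$. This is impossible for small $t$, so $\ell>0$.

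Integrating \eqref{final}, we now find $a\in\R^2$ and $\gamma\in\R$ such that
\[
|\hat\lam-\ell|+|\hat c-a|+|\hat\theta-\gamma-s/\ell^2|
+\|w-Q_{\ell,a,\gamma+s/\ell^2}\|_{H^1}=O(t^n)\quad\text{for every }n.
\]
The function $w$ is supported in $|y|\le t^{-1/2}$ and $Q$ decays exponentially, so the same bound
holds for $\|y(w-Q_{\ell,a,\gamma+s/\ell^2})\|_2$. We return to the variables $(t,x)$ and use
\eqref{rest}. With $S$ as in Section~\ref{constr.sec}, we obtain
\[
\|u(t)-\chi_0S(t)\|_{H^1}=O(t^n)\quad\text{for every }n.
\]
By Theorem~\ref{exist.thm}, $u=U_{\mathbf p}$ in the original time variable. The parameter
$\mathbf p$ is unique, because $\|S_{\mathbf p}(t)-S_{\mathbf p'}(t)\|_2\to0$ as $t\uparrow T$ forces
$\mathbf p=\mathbf p'$.
\end{proof}

\end{document}
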